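\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}

\title{Memory--Sample Lower Bounds for Learning Parities\\ with Repeated Reads in Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a parity on $n$ bits from a stream of random samples requires quadratic memory or
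exponentially many samples. This has been extended to learners that make several passes, provided
that all passes follow the same order. We give lower bounds with no assumption on the order.
A learner that reads each of $T$ samples at most $k$ times, on an arbitrary schedule fixed in
advance, needs $n^2/(2^{O(k)}\log^2 T)$ bits or qubits of memory. If it chooses its reads
adaptively, as a syntactic read-$k$ branching program, it needs $n^2/(2^{O(k)}\log^3 T)$ bits.
Both bounds hold whenever they exceed $n\log n$. In particular, with any constant number of
reshuffled passes, memory $n^{2-\varepsilon}$ forces $2^{n^{\Omega(\varepsilon)}}$ samples.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \emph{parity learning}, a secret $x\in\F_2^n$ is chosen uniformly at random, and a learner tries
to find it from samples $y_t=(a_t,\,a_t\cdot x)$, $t=1,\dots,T$, where the $a_t\in\F_2^n$ are
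independent and uniform. Gaussian elimination solves the problem with $O(n)$ samples and $O(n^2)$
bits of memory. Steinhardt, Valiant and Wager \cite{SVW16} conjectured, and Raz \cite{Raz16} proved,
that a learner who sees each sample once needs $\Omega(n^2)$ bits of memory or $2^{\Omega(n)}$
samples. This theorem is the basic example of a learning task that is infeasible for lack of memory.

Learners usually look at their data more than once, and a line of work has extended the theorem to
several passes \cite{GRT19,LTWY23,Zha26}. These results assume that every pass presents the samples
in \emph{the same order}. Their proofs run the passes side by side, so that each sample is used at
one moment and is fresh at that moment. With two passes in unrelated orders there is no such
moment: much of the future of one pass is the past of the other.

The assumption is a real restriction. A common way to train a model is to reshuffle the data before
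each epoch (see, e.g., \cite{GOP21}), and a learner whose data sits in read-only storage can choose
what to read next. It is therefore natural to ask whether Raz's phenomenon depends on the order.
\begin{quote}
\emph{If each sample may be read a bounded number of times, in any order, does parity learning
still require superlinear memory or superpolynomially many samples?}
\end{quote}
To our knowledge this was open even for two passes in two fixed orders. In this work we show that
the answer is yes, with a nearly quadratic bound on the memory, and even when the order is adaptive.

\subsection{Computational Models}\label{sec:models}

Our programs read a whole sample in one step, and their computation between reads is unrestricted.
Throughout, $H$ is a finite-dimensional vector space over $\F_2$, $P$ is a finite index set, and
the input is a tuple of samples $y=(y_t)_{t\in P}\in H^P$.

\begin{definition}[Oblivious read-$k$ programs]\label{def:obl}
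A function $f:H^P\to[0,1]$ has an \emph{oblivious read-$k$ program of width $w$} if
\[
f(y)=u^{\mathsf T}M_1(y_{t_1})M_2(y_{t_2})\cdots M_\ell(y_{t_\ell})\,v,
\]
where $u,v\in\mathbb R^w$, each $M_i$ is an arbitrary map from $H$ to real $w\times w$ matrices,
and each $t\in P$ occurs at most $k$ times among $t_1,\dots,t_\ell$.
\end{definition}

An \emph{oblivious read-$k$ learner} follows such a schedule $t_1,\dots,t_\ell$. At each step it
applies to its memory an arbitrary operation that depends on the step and on the current sample. If
the memory has $S$ bits or qubits, then the probability of any given output has a program of width
$4^S$, since these operations act linearly on density matrices. The model includes $k$ passes in
$k$ arbitrary orders.

\begin{definition}[Read-$k$ branching programs, \cite{BRS93}]\label{def:bp}
A \emph{branching program} on $H^P$ is a directed acyclic graph with a start node. Each inner node
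is labeled by some $t\in P$ and has one outgoing edge for each value of $y_t$. Each sink is labeled
by an output. The program uses \emph{space $S$} if it has at most $2^S$ inner nodes. It is
\emph{(syntactic) read-$k$} if on every directed path each $t\in P$ labels at most $k$ nodes.
\end{definition}

Here the next sample to be read may depend on the data. For example, the learner may compute the
order of each of $k$ epochs from what it learned in the previous ones. In both models we allow
randomness that is independent of the data, including a random schedule. By averaging, such
randomness can be fixed, and we do not mention it again.

\subsection{Our Results}\label{sec:results}

Besides learning we consider the task of \emph{distinguishing} $T$ parity samples, for a uniform
secret, from $T$ uniform vectors in $\F_2^{n+1}$. Let $n,T\ge2$ and $k\ge1$. Below, $\kappa>0$ is
a small absolute constant.

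\paragraph{Oblivious learners:} Our first result covers every schedule, and quantum memory.

\begin{theorem}[proved in Section~\ref{sec:obl}]\label{thm:obl}
Suppose that
\[
n\log n\;\le\; S\;\le\;\frac{\kappa\, n^2}{2^{6k}\log^2T}.
\]
Then an oblivious read-$k$ learner with $T$ samples and $S$ bits or qubits of memory finds $x$ with
probability at most $2^{-\sqrt S}$. Its distinguishing advantage is also at most $2^{-\sqrt S}$.
\end{theorem}

\paragraph{Adaptive learners:} For classical memory, adaptivity costs one more factor of $\log T$.

\begin{theorem}[proved in Section~\ref{sec:adapt}]\label{thm:adapt}
Suppose that
\[
n\log n\;\le\; S\;\le\;\frac{\kappa\, n^2}{2^{8k}\log^3T}.
\]
Then a read-$k$ branching program with $T$ samples and space $S$ finds $x$ with probability at most
$2^{-\sqrt S}$. Its distinguishing advantage is also at most $2^{-\sqrt S}$.
\end{theorem}

A learner need not use all of its memory, so the theorems also apply to smaller learners. Thus, in
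both models, $o(\log n)$ reads of each of $2^{n^{o(1)}}$ samples require memory $n^{2-o(1)}$. For
constant $k$ and $0<\varepsilon<1$, memory $n^{2-\varepsilon}$ requires
$2^{\Omega(n^{\varepsilon/2})}$ samples in the oblivious model and $2^{\Omega(n^{\varepsilon/3})}$
samples in the adaptive one.

For polynomially many samples and constant $k$, our memory bounds are optimal up to polylogarithmic
factors. We do not obtain the full tradeoff known for a common order, where memory $o(n^2)$ forces
$2^{\Omega(n)}$ samples.

\subsection{Related Work}\label{sec:work}

\paragraph{Learning with bounded memory.}
Raz's theorem was extended to large classes of learning problems in \cite{Raz17,GRT18}, among other
works. Liu, Raz and Zhan \cite{LRZ23} allowed a small linear number of qubits, and Hamoudi, Magniez,
Vidick and Wu \cite{HMVW26} recently proved the quadratic bound for fully quantum memory. All of
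these concern one pass.

Dagan and Shamir \cite{DS18} gave polynomial sample lower bounds for multi-pass learners. For two
passes in the same order, Garg, Raz and Tal \cite{GRT19} showed that parity learning needs
$\Omega(n^{3/2})$ bits or $2^{\Omega(\sqrt n)}$ samples. Lyu, Tal, Wu and Yang \cite{LTWY23}
obtained $\Omega(n^2)$ bits or $2^{\Omega(n)}$ samples for any constant number of passes. The
strongest result is due to Zhang \cite{Zha26}: for $k$ passes in the same order and
$n<T\le2^{\lfloor n/1024\rfloor}$, the memory needed is $\Theta(n+n^2/k)$. His upper bound applies
to our models as well, so the bounds must deteriorate with $k$.

\paragraph{Read-$k$ programs.}
Lower bounds for read-$k$ programs typically find two large sets of variables that are read in
different parts of the computation, and fix all the others. This method goes back to Alon and
Maass \cite{AM88}, Okolnishnikova \cite{Oko91}, and Borodin, Razborov and Smolensky \cite{BRS93}.
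We use the decomposition of \cite{BRS93}. We also use the algebraic form of the method, due to
Anderson, Forbes, Saptharishi, Shpilka and Volk \cite{AFSSV18}, which bounds the rank of the
resulting matrix. The method does not apply directly to learning, because any $n$ linearly
independent samples among the fixed ones determine the secret.

\paragraph{Rank problems.}
Quadratic two-party communication lower bounds for matrix rank and subspace intersection were
proved by Sun and Wang \cite{SW12}, Li, Sun, Wang and Woodruff \cite{LSWW14}, and Sherstov and
Storozhenko \cite{SS24}. Our Lemma~\ref{lem:merge} is a statement of this type, which we prove in
the form we need. It combines a trace norm bound with polynomial approximation, as in
Razborov~\cite{Razb03}. Viewing an acceptance probability as a polynomial in the size of a hidden
subspace is an idea of Koiran, Nesme and Portier \cite{KNP07}.

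\subsection{Proof Technique}\label{sec:technique}

Say that samples are drawn from \emph{$e$ generators} if we choose $e$ random vectors and let each
sample be an independent random linear combination of them. When $e$ is large, these are ordinary
independent samples. When $e\le n/2$, they reveal at most $n/2$ equations about $x$. So it is enough
to show that a program hardly notices the difference between $e$ and $e+1$ generators, for all $e$
from $n/2$ on. Simulating a learner from few equations is also the plan of \cite{Raz16,HMVW26},
where the equations are updated along the stream. We use an induction on the number of samples
instead, in the spirit of the recursive pseudorandom generators of \cite{Nis92,INW94}.

\subsubsection{Oblivious learners}

Split the samples into sets $U,V,W$, where $U$ and $V$ each contain a $2^{-O(k)}$ fraction of them,
so that after fixing $W$ the program is a low-rank matrix between $U$ and $V$. We now let a
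generator be available to only some of the samples, and consider two moves.
\begin{enumerate}
\item \emph{Restricting.} A generator available to all samples may be restricted to $U$, to $V$, or
to $U\cup V$. The samples that lose it form a smaller set. Once the others are fixed, this is the
original question for a smaller program, so the move is undetectable by induction.
\item \emph{Merging.} A generator for $U$ and a generator for $V$ may be replaced by a single
generator for $U\cup V$. This is undetectable by the rank bound, provided that $U$ and $V$ each have
about $k\sqrt S$ further private generators. None of these generators touches $W$, so fixing $W$
reveals nothing about them.
\end{enumerate}
Together the moves turn two common generators into one:
\[
\text{all}+\text{all}\ \longrightarrow\ U+V\ \longrightarrow\ U\cup V\ \longrightarrow\ \text{all}.
\]
The private generators are borrowed from the common ones, using the first move. Each level of the
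induction therefore costs $O(k\sqrt S)$ generators, and there are $2^{O(k)}\log T$ levels.

\subsubsection{Adaptive learners}

An adaptive program is a sum of $2^{O(k^2S)}$ terms, each with its own sets $U,V,W$. We cannot add
up the distinguishing advantages of the terms, since even guessing $x$ gives advantage about
$2^{-n}$. Instead we bound a finite difference of high order, which measures how far the acceptance
probability is from a low-degree polynomial in $2^{-e}$. This difference is small enough to survive
the summation. We then use the fact that the \emph{sum} is bounded to bring the order back down,
which closes the induction. Boundedness plays a similar role in the Fourier growth bounds of
\cite{CHRT18}.

\subsection{Organization}

Section~\ref{sec:prelim} introduces generators and difference operators, and
Section~\ref{sec:moves} analyzes the two moves. Theorems~\ref{thm:obl} and~\ref{thm:adapt} are
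proved in Sections~\ref{sec:obl} and~\ref{sec:adapt}. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\log$ for $\log_2$ and $\N=\{0,1,\dots\}$. All constants in $O(\cdot)$ are absolute. For a
real polynomial $Q$, let $\norm Q$ be the sum of the absolute values of its coefficients. This norm
is submultiplicative. We often use
\begin{equation}\label{eq:products}
\prod_{i\ge1}(1+2^{-i})<2.4,\qquad \prod_{i\ge1}(1-2^{-i})>\tfrac14 .
\end{equation}
Let $[j]_\rho=\prod_{l=0}^{\rho-1}(2^j-2^l)$. This is the number of $j$-tuples that span a given
$\rho$-dimensional space over $\F_2$. It is a polynomial of degree $\rho$ in $2^j$, and it vanishes
for integers $0\le j<\rho$. In a space of dimension $N$, a tuple of $s$ uniform vectors is linearly
dependent with probability at most $2^{s-N}$, and fails to span with probability at most $2^{N-s}$.

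Let $\cO$ be the class of $[0,1]$-valued functions with oblivious read-$k$ programs of width $4^S$.
Let $\cB$ be the class of $\{0,1\}$-valued functions computed by read-$k$ branching programs of
space $S$. Both classes range over all $H$ and $P$. Both are \emph{closed}, by which we mean that
they are preserved under fixing some samples to constants, and under substitutions $y_t=Gu_t+s_t$,
where $G:H'\to H$ is linear and $s_t\in H$.

\subsection{Generators}

\begin{definition}
For $f:H^P\to\mathbb R$ and $e\in\N$, choose $e$ independent uniform vectors in $H$, and draw the
samples independently and uniformly from their span. Let $F_f(e)$ be the expectation of $f$. For
$0\le j\le\dim H$, let $q_f(j)$ be the expectation of $f$ when the samples are drawn instead from
a uniformly random subspace of codimension $j$.
\end{definition}

Consider the Fourier expansion $f(y)=\sum_z\hat f(z)(-1)^{\sum_tz_t(y_t)}$, where
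$z\in(H^*)^P$, and let $\rk z$ be the dimension of the span of the $z_t$.

\begin{lemma}\label{lem:expand}
Let $N=\dim H$ and $\gamma_\rho=\sum_{\rk z=\rho}\hat f(z)$. Then $\gamma_\rho=0$ for
$\rho>\min(N,|P|)$, and
\[
F_f(e)=\sum_{\rho=0}^N\gamma_\rho\,2^{-e\rho},\qquad
q_f(j)=\sum_{\rho=0}^N\gamma_\rho\,\frac{[j]_\rho}{[N]_\rho}.
\]
\end{lemma}
\begin{proof}
If the samples are uniform in a subspace $K$, then the character indexed by $z$ has mean $1$ when
every $z_t$ annihilates $K$, and mean $0$ otherwise. Let $\rk z=\rho$. The span of $e$ random vectors
is annihilated with probability $2^{-e\rho}$. The annihilator of a random subspace of codimension
$j$ is a random $j$-dimensional subspace of $H^*$, and it contains all the $z_t$ with probability
$[j]_\rho/[N]_\rho$.
\end{proof}

The next lemma reduces both theorems to a statement about $F_f$.

\begin{lemma}\label{lem:reduce}
Let $\cC$ be a closed class and $d\le n/2$. Suppose that $|F_f(e+1)-F_f(e)|\le\delta$ for all
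$e\ge d$ and all $f\in\cC$ on $T$ samples. Consider a learner or distinguisher on $T$ samples for
which the probability of each output is a function in $\cC$. Then its success probability, or its
advantage, is at most $4n\delta+5\cdot2^{-n/2}$.
\end{lemma}
\begin{proof}
If $\dim H\le n+1$, then $2n$ generators span $H$ except with probability $2^{1-n}$. Hence, for
$f\in\cC$, the value $F_f(d)$ is within $\varepsilon=2n\delta+2^{1-n}$ of the mean of $f$ on uniform
samples.

For each $x$, parity samples are uniform in $H_x=\{(a,a\cdot x):a\in\F_2^n\}$. Restrict to $H_x$
the probability that the learner outputs $x$. This function is in $\cC$, so its mean changes by at
most $\varepsilon$ if the samples are drawn from $d$ generators in $H_x$. Given the generators, $x$
is uniform on a set of size at least $2^{n-d}$ and is independent of the samples. The success
probability is therefore at most $\varepsilon+2^{d-n}$.

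For a distinguisher, pass to $d$ generators under both input distributions, at a cost of
$2\varepsilon$. Except with probability $2^{d-n}$, the first $n$ coordinates of the generators form
linearly independent vectors. In that case their last coordinates are independent uniform bits
under both distributions. The advantage is therefore at most $2\varepsilon+2^{d-n}$.
\end{proof}

\subsection{Difference operators}

For $D\ge1$, define the polynomial $\pi_D$ and its coefficients $\beta_{D,j}$ by
\[
\pi_D(Y,Z)=\prod_{s=0}^{D-1}(Y-2^{-s}Z)=\sum_{j=0}^D\beta_{D,j}\,Y^{D-j}Z^j .
\]
By \eqref{eq:products}, $\norm{\pi_D}\le5$. Let $X$ be the shift operator $(XF)(e)=F(e+1)$, and let
$\nabla_D=\pi_D(X,1)$. Thus $\nabla_1F(e)=F(e+1)-F(e)$, and $\nabla_D$ annihilates every polynomial
of degree less than $D$ in $2^{-e}$.

\begin{lemma}\label{lem:extract}
Let $D\le N$, and suppose that $q(j)=\sum_{\rho=0}^N\gamma_\rho[j]_\rho/[N]_\rho$ for $0\le j\le D$.
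Then
\[
\Bigl|\sum_{j=0}^D\beta_{D,j}\,q(j)\Bigr|\le2^{-\binom D2-D(N-D)}\,|\gamma_D| .
\]
\end{lemma}
\begin{proof}
For $0\le i<D$ we have $\sum_j\beta_{D,j}2^{ij}=\pi_D(1,2^i)=0$, so the terms with $\rho<D$
contribute nothing. The terms with $\rho>D$ vanish for $j\le D$. The term $\rho=D$ vanishes unless
$j=D$. Finally, $|\beta_{D,D}|=2^{-\binom D2}$ and $[D]_D/[N]_D\le2^{-D(N-D)}$.
\end{proof}

The following identity will let us lower the order of a difference of a bounded function.

\begin{lemma}\label{lem:lower}
For $1\le D<D'$ and $m\ge1$ there are polynomials $Q,R$ with $\norm Q\le8$ and
$\norm R\le40\cdot2^{-Dm}$ such that
\[
Y^{m+D'-D-1}\,\pi_D(Y,Z)=Q(Y,Z)\,\pi_{D'}(Y,Z)+R(Y,Z).
\]
\end{lemma}
\begin{proof}
Expand $\prod_{s=D}^{D'-1}(1-2^{-s}Z)^{-1}=\sum_ib_iZ^i$. The number $2^{Di}b_i$ is a partial sum of
the nonnegative coefficients of $\prod_{s=D+1}^{D'-1}(1-2^{D-s}Z)^{-1}$. So
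$0\le b_i\le4\cdot2^{-Di}$ by \eqref{eq:products}. Put $Q=\sum_{i<m}b_iZ^i$ and
\[
R=\pi_D(1,Z)-Q\,\pi_{D'}(1,Z)=\pi_{D'}(1,Z)\sum_{i\ge m}b_iZ^i .
\]
Then $\norm Q\le8$, and $R$ is a polynomial of degree at most $m+D'-1$ with
$\norm R\le5\cdot8\cdot2^{-Dm}$. Homogenizing to degree $m+D'-1$ gives the identity.
\end{proof}

\subsection{Separating the samples}

We use a variant of the standard averaging argument for read-$k$ programs
\cite{Oko91,BRS93,AFSSV18}. Set
\[
\alpha=\tfrac12\,4^{-k},\qquad L=\lceil\alpha^{-1}\ln T\rceil,\qquad p_\ell=(1-\alpha)^{-\ell}.
\]
Note that $p_L\ge T$ and $L\le2\cdot4^k\log T$.

\begin{lemma}\label{lem:partition}
Let $p=|P|\ge2k$. Let $J_1,\dots,J_h\subseteq P$ be sets of size at most $p/(2k)$ such that each
$t\in P$ lies in at most $k$ of them. Then there is a partition $P=U\sqcup V\sqcup W$ with
$|U|,|V|\ge\alpha p$ such that no $J_i$ meets both $U$ and $V$.
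\end{lemma}
\begin{proof}
By adding singletons we may assume that the sets cover $P$. Color each set red or blue, independently
and uniformly. Let $U$ consist of the indices that lie only in red sets, and $V$ of those that lie
only in blue sets. Each $t$ shares a set with at most $p/2$ indices. For every other index $t'$, the
probability that $t\in U$ and $t'\in V$ is at least $4^{-k}$. So some coloring has
$|U||V|\ge\alpha p^2$, and then both sizes are at least $\alpha p$.
\end{proof}

\section{Restricting and merging generators}\label{sec:moves}

Fix $f:H^P\to[0,1]$ and a partition $P=U\sqcup V\sqcup W$. For $e,a,b,c\in\N$, choose $e+a+b+c$
independent uniform generators in $H$. Of these, $e$ are available to all samples, $a$ only to $U$,
$b$ only to $V$, and $c$ only to $U\cup V$. Each sample is an independent uniformly random linear
combination of the generators available to it. Let $\Phi(e,a,b,c)$ be the expectation of $f$, so
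that $\Phi(e,0,0,0)=F_f(e)$. Let $X,A,B,C$ be the commuting operators that increase the first,
second, third and fourth argument by one.

\subsection{Restricting}

We first pass from generators to subspaces of given codimension.

\begin{lemma}\label{lem:subspace}
Let $D,m\ge1$, and let $g:H^I\to[0,1]$ satisfy $|\nabla_DF_g(e)|\le\delta$ for all $e\ge d$. If
$N=\dim H\ge d+m+D$, then
\[
\Bigl|\sum_{j=0}^D\beta_{D,j}\,q_g(j)\Bigr|\le40\delta+200\cdot2^{-Dm}.
\]
\end{lemma}
\begin{proof}
Let $\gamma_\rho$ be as in Lemma~\ref{lem:expand}, and let $E=\prod_{s=D+1}^N(X-2^{-s})$. The
operator $E\nabla_D$ annihilates $2^{-e\rho}$ for every $0\le\rho\le N$ other than $D$. Hence, by
\eqref{eq:products},
\[
|(E\nabla_DF_g)(0)|=|\gamma_D|\prod_{\substack{0\le s\le N\\ s\ne D}}|2^{-D}-2^{-s}|
\ \ge\ \tfrac1{16}\,2^{-\binom D2-D(N-D)}\,|\gamma_D| .
\]
By Lemma~\ref{lem:extract}, the quantity to be bounded is at most $16\,|(E\nabla_DF_g)(0)|$.

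Write $E=\sum_l(-1)^l2^{-Dl}\sigma_lX^{N-D-l}$, where $\sigma_l$ is the $l$-th elementary symmetric
function of $2^{-1},\dots,2^{-(N-D)}$. Then $\sum_l\sigma_l<2.4$. For $l\le m$ we have $N-D-l\ge d$,
so $|\nabla_DF_g(N-D-l)|\le\delta$. For $l>m$ we use $|\nabla_DF_g|\le5$. Together these give
$|(E\nabla_DF_g)(0)|\le2.4\,\delta+12\cdot2^{-Dm}$.
\end{proof}

\begin{lemma}[Restricting]\label{lem:restrict}
Let $\cC$ be a closed class, and let $D,m\ge1$. Suppose that $|\nabla_DF_g(e)|\le\delta$ for all
$e\ge d$ and all $g\in\cC$ on at most $p'$ samples. Let $f\in\cC$, and suppose that
$|P\setminus U|\le p'$ and $|P\setminus V|\le p'$. Then for $Z\in\{A,B,C\}$, all $e\ge d+m$ and all
$a,b,c\in\N$,
\[
|\pi_D(X,Z)\Phi(e,a,b,c)|\le40\delta+200\cdot2^{-Dm}.
\]
\end{lemma}
\begin{proof}
Let $I$ be $P\setminus U$, $P\setminus V$ or $W$, according as $Z$ is $A$, $B$ or $C$. In each case
$|I|\le p'$. Put $N=e+D$. The quantity in question is $\sum_j\beta_{D,j}\phi_j$, where
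$\phi_j=X^{D-j}Z^j\Phi(e,a,b,c)$.

The experiment defining $\phi_j$ has $N$ generators that are available to all of $P\setminus I$,
of which $j$ are unavailable to $I$. View them as a uniform linear map $G:\F_2^N\to H$. The other
$a+b+c$ generators contribute a summand $s_t$ to the $t$-th sample, and the joint distribution of
these summands does not depend on $j$. So $y_t=Gu_t+s_t$, where $u_t$ is uniform in $\F_2^N$ for
$t\notin I$, and uniform in a fixed subspace of codimension $j$ for $t\in I$.

Replacing $G$ by $Gh^{-1}$ and each $u_t$ by $hu_t$, for a uniform $h\in\GL_N(\F_2)$, does not change
the samples. We may therefore take the subspace to be uniformly random, and independent of $G$, of
the $s_t$, and of $(u_t)_{t\notin I}$. Fixing these three objects turns $f$ into a function
$g\in\cC$ of $(u_t)_{t\in I}$. Then $\phi_j$ is the average of $q_g(j)$ over a distribution on $g$
that does not depend on $j$. Apply Lemma~\ref{lem:subspace} to each $g$.
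\end{proof}

\subsection{Merging}

Say that $f$ has \emph{rank at most $r$ across $(U,V)$} if, for every fixing of $y_W$, the real
matrix of values of $f$ with rows $y_U$ and columns $y_V$ has rank at most $r$.

\begin{lemma}[Merging]\label{lem:merge}
Suppose that $f$ has rank at most $r$ across $(U,V)$, and let $D,m\ge1$. Then for all $a,b\ge m$
and all $e,c\in\N$,
\[
|\pi_D(AB,C)\Phi(e,a,b,c)|\le\sqrt r\;2^{-Dm}.
\]
\end{lemma}
\begin{proof}
The quantity in question is $\sum_j\beta_{D,j}\Phi(e,a+D-j,b+D-j,c+j)$. Put $N=m+D$. In every term,
set aside $e$, $a-m$, $b-m$ and $c$ generators of the four types. Fix them, together with their
coefficients in all samples. This fixes $y_W$ and adds a fixed summand to each other sample. It
suffices to prove the bound for each such fixing.

In the $j$-th term there remain a tuple $G\in H^N$ of generators for $U$ and a tuple $G'\in H^N$ of
generators for $V$. Their first $j$ entries agree, and they are otherwise independent and uniform.
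For arbitrary $G,G'\in H^N$, let $M(G,G')\in[0,1]$ be the expectation of $f$ over the remaining
coefficients. The coefficients for $U$ and for $V$ are independent, so the matrix $M$ has rank at
most $r$. Moreover, $M(G,G')$ depends only on the spans of $G$ and $G'$.

Let $\hat M(\zeta,\zeta')$, for $\zeta,\zeta'\in(H^*)^N$, be the Fourier coefficients of $M$. The
mean $q(j)$ of $M$ in the $j$-th term is the sum of $\hat M(\zeta,\zeta)$ over the tuples $\zeta$
that vanish outside their first $j$ entries. Since $M$ is invariant under $\GL_N(\F_2)$, the
coefficient $\hat M(\zeta,\zeta)$ depends only on the span of $\zeta$. Counting the tuples with a
given span yields
\[
q(j)=\sum_{\rho=0}^N\gamma_\rho\frac{[j]_\rho}{[N]_\rho},\qquad\text{where}\quad
\gamma_\rho=\sum_{\rk\zeta=\rho}\hat M(\zeta,\zeta).
\]
The matrix $\hat M$ has rank at most $r$, and its Frobenius norm is at most $1$ by Parseval's
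identity. So its singular values sum to at most $\sqrt r$. This sum bounds the sum of the absolute
values of the diagonal entries, and hence $|\gamma_D|\le\sqrt r$. Now apply
Lemma~\ref{lem:extract}.
\end{proof}

\section{Lower bounds for oblivious learners}\label{sec:obl}

We begin with the rank bound. It is the analogue, for our programs, of the bound on evaluation
dimension in \cite[Section~4]{AFSSV18}.

\begin{lemma}\label{lem:oblrank}
Let $f$ have an oblivious read-$k$ program of width $w$ on $p\ge2k$ samples. Then there is a
partition $P=U\sqcup V\sqcup W$ with $|U|,|V|\ge\alpha p$ such that $f$ has rank at most $w^{4k^2}$
across $(U,V)$.
\end{lemma}
\begin{proof}
Cut the schedule into consecutive blocks of $\lfloor p/(2k)\rfloor\ge p/(4k)$ steps, the last
possibly shorter. There are at most $4k^2$ blocks. Apply Lemma~\ref{lem:partition} to the sets of
indices read in the blocks. Once $y_W$ is fixed, the matrix product in each block depends only on
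$y_U$ or only on $y_V$. Expanding over the matrix indices between blocks writes $f$ as a sum of at
most $w^{4k^2}$ products of a function of $y_U$ and a function of $y_V$.
\end{proof}

\begin{proposition}\label{prop:obl}
Let $m=\lceil4k\sqrt S\,\rceil$ and $\ell\in\N$. Every $f\in\cO$ on at most $p_\ell$ samples
satisfies
\[
|F_f(e+1)-F_f(e)|\le\delta_\ell:=(4000m)^\ell\,2^{-m}\qquad\text{for all }e\ge d_\ell:=2m+8m\ell .
\]
\end{proposition}
\begin{proof}
Suppose first that $f$ has $p<2k$ samples, and let $e\ge2m\ge2k+m$. Except with probability
$2^{p-e}\le2^{-m-1}$, the coefficient vectors of the samples are linearly independent, in which case
the samples are independent and uniform. So $F_f(e)$ and $F_f(e+1)$ are both within $2^{-m-1}$ of
the mean of $f$. This proves the claim for such $f$ and all $\ell$, and in particular covers
$\ell=0$.

Assume the claim for $\ell$, and let $f$ have $p$ samples, where $2k\le p\le p_{\ell+1}$. Take the
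partition from Lemma~\ref{lem:oblrank}. The complements of $U$ and $V$ have size at most $p_\ell$.
So Lemma~\ref{lem:restrict} with $D=1$ gives, for $Z\in\{A,B,C\}$,
\begin{equation}\label{eq:move1}
|(X-Z)\Phi(e,a,b,c)|\le240\,\delta_\ell\qquad\text{whenever }e\ge d_\ell+m .
\end{equation}

The rank $r$ of $f$ across $(U,V)$ satisfies $\sqrt r\le2^{4k^2S}\le2^{m^2-m}$. By
Lemma~\ref{lem:merge} with $D=m$, we have $|\pi_m(AB,C)\Phi|\le2^{-m}$ whenever $a,b\ge m$.
Lemma~\ref{lem:lower} with $D=1$ and $D'=m$ gives
\[
(AB)^{2m-2}(AB-C)=Q(AB,C)\,\pi_m(AB,C)+R(AB,C).
\]
Since $|\Phi|\le1$, it follows that
\begin{equation}\label{eq:move2}
|(AB-C)\Phi(e,a,b,c)|\le48\cdot2^{-m}\qquad\text{whenever }a,b\ge3m .
\end{equation}

For $e\ge d_\ell+m$, consider the chain
\[
\Phi(e+6m+2,0,0,0)\approx\Phi(e,3m+1,3m+1,0)\approx\Phi(e,3m,3m,1)\approx\Phi(e+6m+1,0,0,0).
\]
The first step uses \eqref{eq:move1} $6m+2$ times, the second uses \eqref{eq:move2} once, and the
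third uses \eqref{eq:move1} $6m+1$ times. The total error is at most
$240(12m+3)\delta_\ell+48\cdot2^{-m}\le\delta_{\ell+1}$. Since $d_\ell+7m+1\le d_{\ell+1}$, this
proves the claim for $\ell+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obl}]
The hypothesis implies $k4^k\sqrt S\log T\le\sqrt\kappa\,n$. For small $\kappa$ it also forces $n$ to
be large. Apply Proposition~\ref{prop:obl} with $\ell=L$. We have
$d_L\le10mL\le100\sqrt\kappa\,n\le n/2$. Since $S\ge n\log n$, we also have
\[
L\le\frac{2\sqrt\kappa\,n}{\sqrt S}\le\frac{2\sqrt\kappa\,\sqrt S}{\log n}.
\]
As $m\le n$, this gives $(4000m)^L\le2^{\sqrt S}$ for small $\kappa$, and so
$\delta_L\le2^{-3\sqrt S}$. By Lemma~\ref{lem:reduce}, the success probability and the advantage are
at most $4n2^{-3\sqrt S}+5\cdot2^{-n/2}$. This is at most $2^{-\sqrt S}$, because
$\sqrt n\le\sqrt S\le\sqrt\kappa\,n$.
\end{proof}

\section{Lower bounds for adaptive learners}\label{sec:adapt}

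In this section the partition of the samples depends on the input. We split the program into terms
with fixed partitions, bound a high-order difference of each term, and then add up the terms.

\subsection{Decomposing a read-$k$ program}

The following is the decomposition of Borodin, Razborov and Smolensky \cite{BRS93}. We include a
proof because we need the terms to have disjoint supports and to remain in $\cB$.

\begin{lemma}\label{lem:decomp}
Every $f\in\cB$ on $p\ge2k$ samples is a sum of at most $2^{11k^2S}$ functions $g\in\cB$. For each of
them there is a partition $P=U\sqcup V\sqcup W$ with $|U|,|V|\ge\alpha p$ such that $g$ has rank at
most $1$ across $(U,V)$.
\end{lemma}
\begin{proof}
We may assume that the program has one accepting sink and one rejecting sink, and that the start
node is an inner node. Put $\theta=\lfloor p/(2k)\rfloor\ge p/(4k)$. For inner nodes $u,v$, let
$J(u,v)$ be the set of labels of all nodes on directed paths from $u$ to $v$, including the
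endpoints. This set can only grow as $v$ moves forward along a path.

Cut the computation path of an accepted input greedily. Let $u_1$ be the start node. Given $u_i$,
let $v_i$ be the last inner node on the path with $|J(u_i,v_i)|\le\theta$, and let $u_{i+1}$ be the
next node on the path. Stop when $u_{h+1}$ is the accepting sink. Call
$\tau=(u_1,v_1,\dots,u_h,v_h)$ the \emph{trace} of the input.

Any choice of paths from $u_i$ to $u_{i+1}$, one for each $i$, concatenates to a path in the program.
So for each $t$ there are at most $k$ values of $i$ such that $t$ labels a node other than $u_{i+1}$
on some path from $u_i$ to $u_{i+1}$. For each $i<h$ there are at least $\theta$ such labels, since
$|J(u_i,u_{i+1})|>\theta$. Hence $(h-1)\theta\le kp$, so $h\le4k^2+1$, and there are at most
$2^{11k^2S}$ traces. For the same reason, each $t$ lies in at most $k$ of the sets $J(u_i,v_i)$.

Fix a trace $\tau$. Let $g_{\tau,i}(y)$ indicate that the computation on $y$, started at $u_i$,
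reaches $v_i$ and moves from there directly to $u_{i+1}$. This function depends only on the samples
in $J(u_i,v_i)$. The product $g_\tau=\prod_ig_{\tau,i}$ equals $1$ exactly on the accepted inputs
with trace $\tau$, by the monotonicity of $J(u_i,\cdot)$. Thus $f=\sum_\tau g_\tau$.
Lemma~\ref{lem:partition}, applied to the sets $J(u_i,v_i)$, gives the required partition for
$g_\tau$.

To compute $g_\tau$, keep for each $i$ the edges on paths from $u_i$ to $v_i$ and the edges from
$v_i$ to $u_{i+1}$. Redirect all other edges to the rejecting sink. By acyclicity, the paths kept for
different $i$ have no node in common, so the new program computes $g_\tau$. It is read-$k$ and has
no additional inner nodes.
\end{proof}

\subsection{Combining the moves at high order}

The next lemma replaces the chain of moves in Proposition~\ref{prop:obl}. Informally, its hypotheses
say that each of $A/X$, $B/X$, $C/X$ and $C/(AB)$ acts on $\Phi$ with eigenvalues in
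$\{1,2,\dots,2^{m-1}\}$. The eigenvalues of $X$ are then of the form $2^{-t}$ with $-m<t<3m$. Those
with $t<0$ cannot occur, because $\Phi$ stays bounded as $e$ grows.

\begin{lemma}\label{lem:combine}
Let $m\ge1$ and $\Phi:\N^4\to[0,1]$. Suppose that at all points whose first coordinate is at least
$d$,
\[
|\pi_m(X,Z)\Phi|\le\eta\quad\text{for }Z\in\{A,B,C\},\qquad\text{and}\qquad
|(AB)^m\pi_m(AB,C)\Phi|\le\eta .
\]
Then $F(e)=\Phi(e,0,0,0)$ satisfies $|\nabla_{3m}F(e)|=O(m^4\eta)$ for all $e\ge d+6m$.
\end{lemma}
\begin{proof}
For a polynomial $Q$ in $X,A,B,C$, let $\sz Q$ be the supremum of $|Q\Phi|$ over the points whose
first coordinate is at least $d$. This is a seminorm, and $\sz{Q'Q}\le\norm{Q'}\,\sz Q$.

\smallskip\noindent\emph{Step 1: splitting into approximate eigenfunctions.}
For $0\le s<m$, let $\pi^{(s)}(X,Z)$ be the product $\pi_m(X,Z)$ with the factor $X-2^{-s}Z$
omitted. Lagrange interpolation gives
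\[
X^{m-1}=\sum_{s=0}^{m-1}\mu_s\,\pi^{(s)}(X,Z),\qquad
\mu_s=\prod_{\substack{0\le s'<m\\ s'\ne s}}(1-2^{s-s'})^{-1}.
\]
Indeed, both sides are homogeneous of degree $m-1$ and agree when $Z=2^sX$, for each $0\le s<m$. By
\eqref{eq:products}, $|\mu_s|\le4$. Multiplying three such identities shows that $X^{3m-3}$ is a
linear combination, with coefficients at most $64$ in absolute value, of the $m^3$ polynomials
\[
\Theta=\pi^{(s_1)}(X,A)\,\pi^{(s_2)}(X,B)\,\pi^{(s_3)}(X,C).
\]

Fix one of them, and note that $\norm\Theta\le125$. Put $A'=2^{-s_1}A$, $B'=2^{-s_2}B$ and
$C'=2^{-s_3}C$. By hypothesis, $\sz{(X-Z')\Theta}\le25\eta$ for each $Z'\in\{A',B',C'\}$. Every
monomial in $X,A',B',C'$ has norm at most $1$ as a polynomial in $X,A,B,C$. Replacing one letter at
a time by $X$, we obtain, for every polynomial $\Gamma$ in three variables,
\begin{equation}\label{eq:subst}
\bigl\langle\bigl(\Gamma(A',B',C')-\Gamma(X,X,X)\bigr)\Theta\bigr\rangle
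\le25\,\eta\,\norm\Gamma\deg\Gamma .
\end{equation}

\smallskip\noindent\emph{Step 2: using the merging relation.}
For an integer $t$, let $\nu_t=\min(1,2^t)$ and $\lambda_t=\nu_t(X-2^{-t})$. Then
$\norm{\lambda_t}=1+2^{-|t|}$, so any product of distinct $\lambda_t$ has norm at most $12$. Let
$I=\{s+s_1+s_2-s_3:0\le s<m\}$, which is contained in the open interval $(-m,3m)$. Define
\[
\Gamma(A',B',C')=(A'B')^m\prod_{t\in I}\nu_t\,(A'B'-2^{-t}C').
\]
As a polynomial in its three arguments, $\Gamma$ has degree $4m$ and norm at most $12$. For
$t=s+s_1+s_2-s_3$ we have
\[
A'B'-2^{-t}C'=2^{-s_1-s_2}(AB-2^{-s}C).
\]
So $\Gamma(A',B',C')$ is $(AB)^m\pi_m(AB,C)$ times a number in $(0,1]$, and therefore
$\sz{\Gamma(A',B',C')\Theta}\le125\eta$. On the other hand,
$\Gamma(X,X,X)=X^{3m}\prod_{t\in I}\lambda_t$. By \eqref{eq:subst},
\[
\Bigl\langle X^{3m}\,\Theta\prod_{t\in I}\lambda_t\Bigr\rangle=O(m\eta).
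\]
Let $\Lambda=\prod_{-m<t<3m}\lambda_t$, which does not depend on $\Theta$. Multiplying by the missing
factors gives $\sz{X^{3m}\Lambda\Theta}=O(m\eta)$. Summing over $\Theta$ gives
$\sz{X^{6m-3}\Lambda}=O(m^4\eta)$. In particular, $|\Lambda F(e)|=O(m^4\eta)$ for all $e\ge d+6m$.

\smallskip\noindent\emph{Step 3: removing the factors with $t<0$.}
We have $\Lambda=\pm\nabla_{3m}\prod_{i=1}^{m-1}(1-2^{-i}X)$. Every bounded sequence $G$ satisfies
\[
\sup_{e\ge d+6m}|(1-2^{-i}X)G(e)|\ \ge\ (1-2^{-i})\sup_{e\ge d+6m}|G(e)| .
\]
Apply this for $i=1,\dots,m-1$ in turn. By \eqref{eq:products}, the supremum of $|\nabla_{3m}F|$ on
this range is at most four times that of $|\Lambda F|$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{prop:adapt}
There is an absolute constant $K\ge1$ such that the following holds for all integers $m\ge2k$ and
$\ell\ge0$. Every $f\in\cB$ on at most $p_\ell$ samples satisfies
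\[
|\nabla_mF_f(e)|\le\delta_\ell:=\bigl(Km^4\,2^{11k^2S}\bigr)^\ell\,2^{-m^2}
\qquad\text{for all }e\ge10m\ell .
\]
\end{proposition}
\begin{proof}
If $f$ has fewer than $m$ samples, then by Lemma~\ref{lem:expand} the function $F_f$ is a polynomial
of degree less than $m$ in $2^{-e}$, so $\nabla_mF_f=0$. This covers $\ell=0$.

Assume the claim for $\ell$, and let $f$ have $p$ samples, where $m\le p\le p_{\ell+1}$. Write
$f=\sum g$ as in Lemma~\ref{lem:decomp}. Fix a term $g$, and define $\Phi$ from $g$ and its
partition. The complements of $U$ and $V$ have size at most $p_\ell$, and $g\in\cB$. Apply
Lemma~\ref{lem:restrict} with $D=m$, and Lemma~\ref{lem:merge} with $D=m$ and $r=1$. They show that
$\Phi$ satisfies the hypotheses of Lemma~\ref{lem:combine} with $d=10m\ell+m$ and
$\eta=240\,\delta_\ell$. Summing the conclusion over the terms, we get
\[
|\nabla_{3m}F_f(e)|=O\bigl(m^4\,2^{11k^2S}\,\delta_\ell\bigr)\qquad\text{for all }e\ge10m\ell+7m .
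\]
Lemma~\ref{lem:lower} with $D=m$ and $D'=3m$ gives $X^{3m-1}\nabla_m=Q(X,1)\nabla_{3m}+R(X,1)$. Since
$|F_f|\le1$, it follows that
\[
|\nabla_mF_f(e)|\le O\bigl(m^4\,2^{11k^2S}\,\delta_\ell\bigr)+40\cdot2^{-m^2}
\qquad\text{for all }e\ge10m\ell+10m .
\]
The right-hand side is at most $\delta_{\ell+1}$ if $K$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adapt}]
Let $m=\lceil4k\sqrt{SL}\,\rceil$. The hypothesis implies
$k8^k\sqrt S\log^{3/2}T\le\sqrt\kappa\,n$, and so
\[
d:=12mL\le60k\sqrt S\,L^{3/2}\le170\sqrt\kappa\,n\le n/2 .
\]
As before, a small $\kappa$ forces $n$ to be large. Since $m\le n\le S$, we have $Km^4\le2^S$. So
Proposition~\ref{prop:adapt} gives, for every $f\in\cB$ on $T$ samples and all $e\ge10mL$,
\[
|\nabla_mF_f(e)|\le2^{12k^2SL-m^2}\le2^{-m^2/4}\le2^{-m}.
\]
Lemma~\ref{lem:lower} with $D=1$ and $D'=m$ now yields $|F_f(e+1)-F_f(e)|\le48\cdot2^{-m}$ for all
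$e\ge10mL+2m$, and in particular for all $e\ge d$. By Lemma~\ref{lem:reduce}, the success probability
and the advantage are at most $192n\,2^{-4\sqrt S}+5\cdot2^{-n/2}\le2^{-\sqrt S}$.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:concl}

We have shown that a bounded number of reads per sample, in whatever order, does not let a learner
avoid nearly quadratic memory unless it uses $2^{n^{\Omega(1)}}$ samples. Several questions remain.

The main one is whether, for constant $k$, memory $o(n^2)$ forces $2^{\Omega(n)}$ samples. Our
argument spends at least $\sqrt S$ generators on each of about $\log T$ levels, and it seems that
a different idea is needed to avoid this loss. The question is open already for two passes.

Our bounds deteriorate exponentially with $k$, and say nothing once $k\ge\log n$. For a common order
the right dependence is $1/k$ \cite{Zha26}. It would be interesting to prove a polynomial dependence
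for arbitrary orders, or to find a schedule that does substantially better than repeated passes.

Finally, Theorem~\ref{thm:adapt} bounds the number of reads on every path of the program. We do not
know whether it is enough to bound them on the paths that some input follows. We also do not know
whether the results extend to the general learning problems of \cite{Raz17,GRT18}, where the linear
structure that we use is absent.

\end{document}
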